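\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{mechanism}{Mechanism}
\newcommand{\E}{\mathbb E}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\Bench}{\OPT_{\mathsf{Bench}}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\ve}{\varepsilon}

\title{Improved and Tight Bounds for Multidimensional\\ Budget-Feasible Mechanism Design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In multidimensional budget-feasible mechanism design, a buyer with a budget procures items from $k$ players, each of whom has a private cost function on bundles of her own items. Neogi, Pashkovich and Swamy introduced this problem, along with a benchmark that excludes one player's contribution. For XOS valuations they obtained ratio $64$ with a budget-feasible-in-expectation mechanism and $145$ with a universally budget-feasible one. For subadditive valuations they obtained $O(\log k)$.

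We reduce the first ratio to $2$, still in polynomial time with a demand oracle, and the second to $8$. For subadditive valuations the corresponding ratios are $7/2$ and $12$. If the benchmark excludes $\ell$ players, we show that the optimal ratio in expectation converges, as $\ell\to\infty$, to $e/(e-1)$ for XOS valuations and to $2$ for subadditive valuations. Finally, we prove that the optimal \emph{deterministic} ratio against the original benchmark is exactly $k-1$, and that it drops to a constant once three players are excluded. All our mechanisms allow arbitrary monotone costs.
\end{abstract}

\section{Introduction}

A buyer has a budget $B$ and a public valuation $v:2^U\to\mathbb R_+$. The items $U$ are partitioned into public sets $G_1,\dots,G_k$. Player $i$ owns $G_i$ and has a private monotone cost function $c_i:2^{G_i}\to\mathbb R_+$ with $c_i(\emptyset)=0$. Write $c(S)=\sum_i c_i(S\cap G_i)$ and $G_I=\bigcup_{i\in I}G_i$. A \emph{budget-feasible} mechanism is truthful, individually rational (IR), and pays at most $B$ in total.

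Neogi, Pashkovich and Swamy~\cite{NPS} showed that a single powerful player can prevent such mechanisms from approximating $\OPT=\max\{v(S):c(S)\le B\}$. They proposed the benchmarks
\[
\Bench(\ell)=\max_{S:\,c(S)\le B}\ \min_{|I|\le \ell}\ v(S-G_I),
\]
of which $\Bench=\Bench(1)$ is the principal one. Their main result is a constant-factor approximation to $\Bench$ for XOS valuations. They also prove a lower bound of $e/(e-1)$.

\subsection{Our contributions and results}

Throughout, $v$ is monotone and subadditive, with $v(\emptyset)=0$. We make no further assumption on costs; in particular, an item may cost more than $B$. Our randomized guarantees hold against the stronger benchmarks
\[
L_\ell=\min_{|I|\le\ell}\OPT_{-I}\ \ge\ \Bench(\ell),
\quad\text{where}\quad
\OPT_{-I}=\max\{v(S):S\subseteq U-G_I,\ c(S)\le B\}.
\]
Table~\ref{tab} summarizes the results.

\begin{table}[ht]
\centering\small
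\begin{tabular}{l|c|c|c|l}\hline
Mechanism type & $\ell$ & XOS & Subadditive & Theorem\\ \hline
BF in expectation & $1$ & $2$ \ [$64$] & $7/2$ \ [$O(\log k)$] & \ref{thm:exp}\\
BF in expectation & $\to\infty$ & $\frac{e}{e-1}+o(1)$, tight & $2+o(1)$, tight & \ref{thm:limit}, \ref{thm:randlb}\\
Universally BF & $1$ & $8$ \ [$145$] & $12$ \ [$O(\log k)$] & \ref{thm:univ}\\
Deterministic & $1$ & $k-1$, tight & $k-1$, tight & \ref{thm:detlb}\\
Deterministic & $3$ & $149$ & $149$ & \ref{thm:det}\\ \hline
\end{tabular}
\caption{Ratios relative to $\Bench(\ell)$. BF means budget-feasible. The ratios of~\cite{NPS} are in brackets.}
\label{tab}
\end{table}

The $2$-approximation runs in polynomial time with a demand oracle, as does the $64$-approximation that it replaces. We make no running-time claim for the other mechanisms.

The second row holds on every instance, and it also settles large markets. If $v(G_i)\le\tau\cdot\OPT$ for all $i$, then $L_\ell\ge(1-\ell\tau)\OPT$, so the ratios against $\OPT$ tend to $e/(e-1)$ and $2$ as $\tau\to0$. The fourth row shows that every constant-factor mechanism for $\Bench$ must be randomized, even for additive valuations and costs.

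We do not determine the optimal ratio in expectation for $\ell=1$. It lies in $[e/(e-1),2]$ for XOS valuations and in $[2,7/2]$ for subadditive ones. We also leave open whether a deterministic constant ratio is possible for $\ell=2$.

\subsection{Technical overview}

\paragraph{Logarithmic objectives.}
The mechanisms of~\cite{NPS} discard half of the players in order to learn the scale of the optimum. We instead maximize the logarithm of the value minus the cost, which needs no scale. The resulting VCG payments fit in the budget unless one player supplies most of the value. We therefore cap each payment, and show that a player who reaches the cap delivers enough value by herself. To get a small ratio, we split the lottery into slots in which value carries different weights.

\paragraph{Reaching the optimal constants.}
When a target value is known, we give VCG mechanisms with essentially optimal ratios. For subadditive valuations the objective is \emph{convex} in a smoothed value. The players can then agree on a target by rounding the numbers $L_j$ to a random grid.

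\paragraph{Deterministic mechanisms.}
A player who earns a rent on a small item will decline to sell a very valuable item whose cost is close to $B$. Some other player then earns a rent too, which makes the valuable item unaffordable. That item still counts towards the benchmark, and the second player becomes a monopolist. This yields the lower bound. Excluding three players leaves only bundles of cost at most $B/3$, and the budget then suffices to overcome the rents.

\subsection{Related work}

Singer~\cite{Singer} introduced budget-feasible mechanisms, for players who own one item each. In that setting, Bei et al.~\cite{BCGL} obtained a constant ratio for XOS valuations, and Anari, Goel and Nikzad~\cite{AGN} obtained the optimal ratio $e/(e-1)$ for additive valuations in large markets. Our slot weights are a discrete form of their logarithmic allocation rule, and we reuse their hard distribution.

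Anagnostides et al.~\cite{ABL} recently gave a polynomial-time constant-factor mechanism for subadditive valuations, also with single-item players. The ideas of maximizing a potential, bounding payments by marginal contributions, and replacing $v$ by a self-bounding proxy come from that work. We prove the versions that we need.

Applying VCG to a range of lotteries is the maximal-in-distributional-range method~\cite{LS,DD}. Random rounding to reach a consensus is due to Goldberg and Hartline~\cite{GH}, and cross-checking the consensus is due to Ha and Hartline~\cite{HH}. Our single-winner offers adapt Mechanism \textsc{2ndOpt} of~\cite{NPS}. Our deterministic lower bound uses a chain of cost types, like the single-player lower bounds of~\cite{CC,NPS}.

\section{Preliminaries}

We assume $k\ge2$, and scale so that $B=1$ unless stated otherwise. Write $S_{-i}=S-G_i$ and $\OPT_{-i}=\OPT_{-\{i\}}$. Let $\opt_i=\max\{v(T):T\subseteq G_i,\ c_i(T)\le1\}$. A valuation is \emph{XOS} if it is a maximum of nonnegative additive functions. In that case every set $S$ has a \emph{supporting} nonnegative additive function $w\le v$ with $w(S)=v(S)$.

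\paragraph{Mechanisms and menus.}
A mechanism is \emph{universally budget-feasible} if it is a distribution over deterministic budget-feasible mechanisms. It is \emph{budget-feasible in expectation} if it is truthful in expectation, IR with probability $1$, and pays at most $B$ in expectation. In both cases, a player who supplies nothing is paid nothing.

We describe mechanisms by menus. An entry of player $i$'s menu is a lottery over subsets of $G_i$, together with a price. The menu depends only on $c_{-i}$ and contains the null entry $(\emptyset,0)$, and no entry pays a positive price for supplying nothing. Assigning each player an entry of maximum reported utility is truthful in expectation, however ties are broken and lotteries are correlated. To make it IR with probability $1$, pay a player who supplies a nonempty bundle its reported cost, plus her expected utility divided by the probability of supplying a nonempty bundle. The expected payment then equals the price.

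\paragraph{VCG menus.}
Let $X$ be a compact set of \emph{plans}, each determining a lottery over subsets of $U$. Set functions are extended to plans by taking expectations, and $c_{-i}(x)=c(x)-c_i(x)$. Suppose that for each $x\in X$, the set $X$ contains a plan $x_{-i}$ whose lottery is that of $x$ with $G_i$ deleted. Let $X_{-i}$ be the set of plans that never use $G_i$. For a continuous $\Phi:X\to\mathbb R\cup\{-\infty\}$ that is not identically $-\infty$ on any $X_{-i}$, put
\begin{equation}\label{eq:vcg}
h_i=\max_{x\in X_{-i}}\bigl(\Phi(x)-c(x)\bigr),\qquad p_i(x)=\Phi(x)-c_{-i}(x)-h_i .
\end{equation}
Player $i$'s \emph{VCG menu} offers her share of each plan $x$ at price $p_i(x)$. Her utility is $\Phi(x)-c(x)-h_i$, so a maximizer $x^*$ of $\Phi-c$ is a best entry for every player. Since $h_i\ge\Phi(x^*_{-i})-c_{-i}(x^*)$, we have
\begin{equation}\label{eq:marg}
p_i(x^*)\le\Phi(x^*)-\Phi(x^*_{-i}).
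\end{equation}

\paragraph{A proxy for the valuation.}
Let $S[t]$ be the random set that keeps each part $S\cap G_i$ independently with probability $t$, and let $f_S(t)=\E\,v(S[t])$. Monotonicity and subadditivity give the first relation below. Differentiating the multilinear extension gives the second.
\begin{equation}\label{eq:thin}
f_S(t)+f_S(t')\ge v(S)\ \text{ if }t+t'\ge1,\qquad\quad
\sum_i\bigl(f_S(t)-f_{S_{-i}}(t)\bigr)=t f_S'(t).
\end{equation}

\begin{lemma}\label{lem:proxy}
Let $(\theta,\mu)=(1,1)$ if $v$ is XOS, and $(\theta,\mu)=(3/4,2)$ otherwise. There is a monotone subadditive function $F$ with $0\le F\le v$ such that, for every $S$,
\[
\text{\rm(a)}\ \ \sum_i\bigl(F(S)-F(S_{-i})\bigr)\le F(S),\qquad\qquad
\text{\rm(b)}\ \ \E\,F(S[\theta])\ge v(S)/\mu .
\]
In particular, $F\ge v/2$ and $F(S)-F(S_{-i})\le v(S\cap G_i)$.
\end{lemma}

\begin{proof}
If $v$ is XOS, take $F=v$. For $w$ supporting $S$ we have $v(S)-v(S_{-i})\le w(S\cap G_i)$, which gives (a). Otherwise, take
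\[
F(S)=\int_1^2 f_S(1/u)\,du=\int_{1/2}^1 f_S(t)\,t^{-2}\,dt .
\]
This function is monotone, subadditive and at most $v$. By~\eqref{eq:thin} and integration by parts, the sum in (a) equals
\[
\int_{1/2}^1 f_S'(t)\,t^{-1}\,dt=v(S)-2f_S(1/2)+F(S)\le F(S).
\]
For (b), we have $\E F(S[3/4])=\int_1^2f_S(\frac3{4u})\,du$. Pair $u$ with $3-u$. Since $\frac3{4u}+\frac3{4(3-u)}\ge1$, \eqref{eq:thin} shows that the integral is at least $v(S)/2$.
\end{proof}

We fix $F,\theta,\mu$ from now on. The next lemma bounds a sum of capped payments.

\begin{lemma}\label{lem:cap}
Let $\beta>0$ and $\kappa\in[1/2,1]$ satisfy $e^{-\kappa/\beta}+e^{-(1-\kappa)/\beta}\le1$. If $z_i\ge0$ and $\sum_iz_i\le1$, then $\sum_i\min\{\kappa,-\beta\ln(1-z_i)\}\le1$.
\end{lemma}

\begin{proof}
Let $z^*=1-e^{-\kappa/\beta}$. The hypotheses give $z^*\ge e^{-(1-\kappa)/\beta}$ and $z^*\ge1/2$. Lowering each $z_i$ to $\min\{z_i,z^*\}$ does not change the sum. On the polytope $\{0\le z_i\le z^*,\ \sum_iz_i\le1\}$ the sum is convex, so it is maximized at a vertex. A vertex has at most two nonzero coordinates, namely $z^*$ and $1-z^*$. These contribute $\kappa$ and $-\beta\ln z^*\le1-\kappa$.
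\end{proof}

\section{Impossibility results and lower bounds}

\begin{theorem}\label{thm:detlb}
For $k\ge3$, no deterministic budget-feasible mechanism has ratio less than $k-1$ relative to $\Bench$, even for additive valuations and costs. Ratio $k-1$ is achievable for subadditive valuations and arbitrary costs.
\end{theorem}

\begin{proof}
For the upper bound, Mechanism \textsc{2ndOpt} is deterministic and budget-feasible, and obtains at least the second-largest $\opt_i$ \cite[Theorem~5.2 and Corollary~5.3]{NPS}. Excluding a player with the largest $\opt_i$ shows, by subadditivity, that $\Bench$ is at most $k-1$ times this value.

For the lower bound, let $n=2k+1$, $M=2k^2$ and $\delta=1/(2k)$. Each player owns items $0,1,\dots,n$, and her item $j$ has value $M^j$. Call item $0$ her \emph{base item}. Call an item \emph{unavailable} if it costs $2$; such an item is never bought. Suppose that some mechanism has ratio less than $k-1$. It must obtain value more than $1$ whenever $\Bench\ge k-1$.

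\emph{Step 1.} Let all base items cost $1/k$, and let all other items be unavailable. Then $\Bench=k-1$. So some player $q$ sells her base item, and is paid at least $1/k$.

\emph{Step 2.} Change $q$'s costs so that her base item costs $0$ and her item $n$ costs $1-\delta$. She can earn utility $1/k$ by reporting her old costs. Selling item $n$ would give her utility at most $\delta<1/k$, so that item is not bought. We still have $\Bench\ge k-1$, so at least two base items are bought. Hence some player $q'\ne q$ sells only her base item, and is paid at least $1/k$.

\emph{Step 3.} Fix all costs other than those of $q'$. For $1\le j\le n$, let $d^j$ be the type of $q'$ in which items $0,\dots,j-1$ are free, item $j$ costs $\delta$, and the later items are unavailable. Let $u_j$ be her utility under $d^j$. She can report her costs from Step~2, so $u_j\ge1/k$. She is therefore paid more than $\delta$, and the mechanism cannot afford item $n$ of $q$.

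Item $n$ of $q$ and item $j$ of $q'$ together cost $1$, so $\Bench\ge M^j$. All the other available items have total value at most $(k+2)M^{j-1}<M^j/(k-1)$. The mechanism must therefore buy item $j$ from $q'$. The bundle that she sells costs $\delta$ under $d^j$ and nothing under $d^{j+1}$, so truthfulness gives $u_{j+1}\ge u_j+\delta$. Thus $u_n\ge1/k+2k\delta>1$, which exceeds the budget.
\end{proof}

The first part of the next theorem is the argument of~\cite{AGN}, which~\cite{NPS} applies to $\ell=1$.

\begin{theorem}\label{thm:randlb}
Fix $\ell\ge1$. Relative to $\Bench(\ell)$, no budget-feasible-in-expectation mechanism has ratio less than $e/(e-1)$ for all additive valuations, or less than $2$ for all subadditive valuations.
\end{theorem}

\begin{proof}
Each player owns one item, and we let $k\to\infty$. Let $x_i(c)$ be the probability that $i$ sells, and let $P_i(c)$ be her expected payment. In each case we compare the mechanism with the benchmark on average over random costs.

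\emph{Additive valuations.} Let $v(S)=|S|$. Draw the costs independently with distribution function $D(t)=1/(e(1-t))$ on $[0,1-1/e]$, which has mean $1-2/e$. Take $B=(1-2/e)k+k^{2/3}$. Then $\Bench(\ell)=k-\ell$ with probability $1-o(1)$.

Fix $c_{-i}$. Truthfulness and IR imply that $x_i$ is nonincreasing in $c_i$ and that $P_i(t)\ge tx_i(t)+\int_t^1x_i(s)\,ds$. So $x_i$ is a mixture of posted prices, and $P_i$ is at least the payment of that mixture. Posting the price $t$ gives $\E[x_i-P_i]=(1-t)\Pr[c_i\le t]\le1/e$. Hence the expected value is at most $B+k/e=(1-1/e)k+o(k)$.

\emph{Subadditive valuations.} Let $v(S)=2$ if $|S|\ge k-\ell$, and $v(S)=1$ for all other nonempty $S$. Fix a small $\eta>0$. Let each cost independently be $1$ with probability $\eta$ and $0$ otherwise, and take $B=2\eta k$.

Truthfulness and IR give $P_i(0,c_{-i})\ge P_i(1,c_{-i})\ge x_i(1,c_{-i})$. So the number $Y$ of purchased items of cost $1$ satisfies
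\[
\E Y=\eta\sum_i\E\,x_i(1,c_{-i})\le\eta B=2\eta^2k.
\]
With probability $1-o(1)$, between $\eta k/2+\ell$ and $2\eta k$ items cost $1$. In that event $\Bench(\ell)=2$, and obtaining value $2$ requires $Y\ge\eta k/2$. By Markov's inequality, the expected value is at most $1+4\eta+o(1)$. Now let $\eta\to0$.
\end{proof}

\section{Budget-feasible-in-expectation mechanisms}

We use the following constants:
\[
N=20,\qquad \beta=\tfrac{13}{20},\qquad \kappa=\tfrac34,\qquad r=1.001,\qquad
s_j=\beta\bigl(1-(\tfrac{13}{14})^j\bigr)\quad(0\le j\le N).
\]
Let $\sigma=s_N=0.50235\ldots$. The weights satisfy the first identity below, and summing it gives the second:
\begin{equation}\label{eq:weights}
s_j-s_{j-1}=\frac1N\Bigl(1-\frac{s_j}\beta\Bigr),\qquad\qquad \frac1N\sum_{j=1}^Ns_j=\beta(1-\sigma).
\end{equation}

A plan is a tuple $x=(x_1,\dots,x_N)$ of lotteries over subsets of $U$, which we call \emph{slots}. It is executed by sampling from a uniformly random slot. Define
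\[
V(x)=\frac1N\sum_jF(x_j),\qquad\qquad Q(x)=\frac1N\sum_js_jF(x_j).
\]
We use a piecewise-linear substitute $\phi$ for $\beta\ln(\cdot)$, so that all computations are rational. Set $\phi(r^j)=j\beta(r-1)/r$ for $j\in\mathbb Z$, interpolate linearly, and put $\phi(0)=-\infty$. Then $\phi$ is concave, and its one-sided derivatives at $z>0$ lie in $[\beta/(rz),\,\beta/z]$.

\begin{mechanism}\label{mech:exp}
If $v(U-G_i)=0$ for some $i$, buy nothing. (This condition is public, and it forces $L_1=0$.) Otherwise let $\Phi=\phi\circ Q$, and define $p_i$ by~\eqref{eq:vcg}.
\begin{enumerate}
\item Compute a maximizer $x^*$ of $\Phi-c$. Call $i$ \emph{capped} if $p_i(x^*)>\kappa$.
\item Sample one set $S$ from $x^*$. Each uncapped player $i$ supplies $S\cap G_i$ at price $p_i(x^*)$.
\item Each capped player $i$ supplies her share of a plan that minimizes $c_i(x)$ subject to $p_i(x)\ge\kappa$. Her price is $\kappa$.
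\end{enumerate}
\end{mechanism}

For the running time, we assume that values and costs are rationals of polynomial bit length. A \emph{demand oracle} maximizes $v(S)-\sum_i\lambda_ic_i(S\cap G_i)$, for given $\lambda_i\ge0$, over the subsets of $U$ or of some $U-G_i$. This is the oracle of~\cite{NPS} for any cost classes closed under scaling, such as arbitrary, superadditive or additive costs.

\begin{theorem}\label{thm:exp}
Mechanism~\ref{mech:exp} is budget-feasible in expectation. Its expected value is at least $L_1/2$ for XOS valuations, and at least $2L_1/7$ for subadditive valuations. For XOS valuations it runs in polynomial time given a demand oracle.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:bf} proves budget feasibility, and Lemma~\ref{lem:poly} bounds the running time. Assume $L_1>0$, and put
\[
\nu=\sigma+\theta(1-\sigma)\le1,\qquad\qquad y=\frac{\sigma L_1}{r\mu\nu}.
\]
For XOS valuations, $y=\sigma L_1/r>0.501L_1$. For subadditive valuations, $y=\frac{2\sigma}{r(3+\sigma)}L_1>0.286L_1>2L_1/7$.

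If nobody is capped, the expected value is at least $V(x^*)$, which is at least $y$ by Lemma~\ref{lem:slots}(a). If some player is capped, her items alone have expected value more than $y$ by Lemma~\ref{lem:alone}.
\end{proof}

\begin{lemma}\label{lem:bf}
Mechanism~\ref{mech:exp} is budget-feasible in expectation.
\end{lemma}

\begin{proof}
Consider the menu that offers $i$ her share of each plan $x$ at price $\min\{\kappa,p_i(x)\}$. If $i$ is uncapped, $x^*$ is a best entry. Suppose that $i$ is capped, and take any $x$ with $-\infty<p_i(x)<\kappa$. The segment from $x$ to $x^*$ contains a plan $x'$ with $p_i(x')=\kappa$. The function $p_i-c_i$ is concave and is maximized at $x^*$, so $i$ weakly prefers $x'$ to $x$. Hence step~3 assigns her a best entry. This proves truthfulness and IR.

Let $z_i=1-Q(x^*_{-i})/Q(x^*)$. Then $z_i\ge0$, and $\sum_iz_i\le1$ by Lemma~\ref{lem:proxy}(a). By~\eqref{eq:marg} and $\phi'(z)\le\beta/z$, player $i$'s price is at most $\min\{\kappa,-\beta\ln(1-z_i)\}$. Lemma~\ref{lem:cap} applies, because $e^{-15/13}+e^{-5/13}<0.997$.
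\end{proof}

\begin{lemma}\label{lem:slots}
\emph{(a)} $V(x^*)\ge y$.

\emph{(b)} Let $a\ge0$, and let $x$ maximize $\phi(Q(x)+a)-c(x)$ over $X_{-i}$. Then $Q(x)+a\ge\beta(1-\sigma)y+\sigma a$.
\end{lemma}

\begin{proof}
We treat both parts together. In (a), take $x=x^*$ and $a=0$, and call every set \emph{allowed}. In (b), the allowed sets are the subsets of $U-G_i$. In both cases some allowed set $O$ has $c(O)\le1$ and $v(O)\ge L_1$. Write $V=V(x)$, $q=Q(x)/\beta$ and $b=q+a/\beta$.

By first-order optimality, $x$ maximizes $\lambda Q-c$ for some supergradient $\lambda$ of $\phi$ at $\beta b$, and $\lambda\ge1/(rb)$. So each slot $x_j$ maximizes $\lambda s_jF-c$ over lotteries on allowed sets. It follows that $F(x_j)$ is nondecreasing in $j$. Chebyshev's sum inequality and~\eqref{eq:weights}, together with $s_j\le\beta$, give
\begin{equation}\label{eq:cheb}
(1-\sigma)V\le q\le V.
\end{equation}

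Let $W(t)$ be the maximum of $tF(S)-c(S)$ over allowed sets $S$. Then $W(0)=0$. Since $x_j$ attains $W(\lambda s_j)$, we have $W(\lambda s_j)-W(\lambda s_{j-1})\le\lambda(s_j-s_{j-1})F(x_j)$. Summing over $j$ and using~\eqref{eq:weights} yields $W(\lambda\sigma)\le\lambda(V-q)$. On the other hand, the random set $O[\theta]$ has expected cost at most $\theta$, so $W(\lambda\sigma)\ge\lambda\sigma L_1/\mu-\theta$ by Lemma~\ref{lem:proxy}(b). Therefore
\[
\sigma L_1/\mu\le V-q+\theta rb\le r(V-q+\theta b),\qquad\text{that is,}\qquad \nu y\le V-q+\theta b .
\]

In (a) we have $b=q$. By~\eqref{eq:cheb}, $\nu y\le V-(1-\theta)(1-\sigma)V=\nu V$.

In (b), \eqref{eq:cheb} gives $V-q\le\frac\sigma{1-\sigma}(b-a/\beta)$. Thus $(1-\sigma)\nu y\le\nu b-\sigma a/\beta$. Since $\nu\le1$, we get $\beta b\ge\beta(1-\sigma)y+\sigma a$.
\end{proof}

\begin{lemma}\label{lem:alone}
If player $i$'s share of a plan $x$ has expected value at most $y$, then $p_i(x)<\kappa$.
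\end{lemma}

\begin{proof}
Let $\psi(a)=\max_{x'\in X_{-i}}\bigl(\phi(Q(x')+a)-c(x')\bigr)$, so that $\psi(0)=h_i$. By Lemma~\ref{lem:proxy}, $Q(x)\le Q(x_{-i})+\sigma y$. Hence $p_i(x)\le\psi(\sigma y)-\psi(0)$.

Let $\Delta>0$ be small, and let $a\ge\Delta$. Use the maximizer for $\psi(a)$ as a candidate for $\psi(a-\Delta)$. By Lemma~\ref{lem:slots}(b) and $\phi'(z)\le\beta/z$,
\[
\psi(a)-\psi(a-\Delta)\le\frac{\beta\Delta}{\beta(1-\sigma)y+\sigma a-\Delta}.
\]
Summing over a partition of $[0,\sigma y]$ and letting $\Delta\to0$ gives
\[
p_i(x)\le\int_0^{\sigma y}\frac{\beta\,da}{\beta(1-\sigma)y+\sigma a}
=\frac\beta\sigma\ln\Bigl(1+\frac{\sigma^2}{\beta(1-\sigma)}\Bigr)<0.747<\kappa.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:poly}
For XOS valuations, Mechanism~\ref{mech:exp} runs in polynomial time given a demand oracle.
\end{lemma}

\begin{proof}
Here $F=v$. Fix $i$, and consider the polyhedron
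\[
P=\{(z,t,t'):\ z\le Q(x),\ t\ge c_i(x),\ t'\ge c_{-i}(x)\text{ for some }x\in X\}\subseteq\mathbb R^3,
\]
as well as its analogue for $X_{-i}$. A linear objective that is bounded on $P$ separates over the slots, so it can be optimized with $N$ demand queries. By the equivalence of optimization and separation~\cite{GLS}, we can solve linear programs over $P$ with explicit side constraints in polynomial time. We can also decompose their solutions into plans of polynomial support.

Since $\phi$ is concave and piecewise linear, $h_i$, $x^*$ and the plan in step~3 are solutions of such programs. Only polynomially many pieces of $\phi$ matter. Indeed, let $x^0$ buy $U-G_i$ with probability $1/(1+c(U))$ in every slot. Each of the required plans has $Q\le v(U)$ and $\phi(Q)\ge h_i\ge\phi(Q(x^0))-1$.
\end{proof}

\section{Optimal ratios when more players are excluded}

Theorem~\ref{thm:randlb} shows that the leading constants in the next result cannot be improved.

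\begin{theorem}\label{thm:limit}
For every $\ell\ge2$ there are budget-feasible-in-expectation mechanisms with expected value at least $\bigl(\alpha-O(\sqrt{\ln\ell/\ell})\bigr)L_\ell$. Here $\alpha=1-1/e$ for XOS valuations, and $\alpha=1/2$ for subadditive valuations.
\end{theorem}

We first construct a mechanism $\mathcal M_y$ for each given target $y>0$, and then show how to choose the target truthfully. Each $\mathcal M_y$ uses VCG menus, and respects the budget whether or not the target is attainable.

\subsection{Mechanisms with a known target}

\begin{lemma}\label{lem:subtarget}
For subadditive $v$, there is a budget-feasible-in-expectation mechanism $\mathcal M_y$ with expected value at least $y/2$ whenever $\OPT\ge y$.
\end{lemma}

\begin{proof}
Let $H(S)=\int_0^1f_S(t)\,dt$. By~\eqref{eq:thin} and integration by parts,
\[
H(S)\ge v(S)/2,\qquad\qquad\sum_i\bigl(H(S)-H(S_{-i})\bigr)=v(S)-H(S).
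\]
Also $H\le\frac k{k+1}v$, because $S[t]$ is empty with probability at least $(1-t)^k$. Let the plans be the lotteries $x$ with $v(x)\le y/2$. Use the VCG menus for
\[
\Phi(x)=-\ln\bigl(y/2-H(x)\bigr),
\]
which is finite on all plans. By~\eqref{eq:marg} and $\ln(1+z)\le z$, the total price is at most
\[
\sum_i\frac{H(x^*)-H(x^*_{-i})}{y/2-H(x^*)}=\frac{v(x^*)-H(x^*)}{y/2-H(x^*)}\le1 .
\]

Let $O$ satisfy $c(O)\le1$ and $v(O)\ge y$, and suppose that $v(x^*)<y/2$. For small $\ve>0$, the mixture $x'=(1-\ve)x^*+\ve O$ is a plan. Since $H(O)\ge y/2$, we have $y/2-H(x')\le(1-\ve)(y/2-H(x^*))$. So $\Phi$ increases by at least $-\ln(1-\ve)>\ve$, while the cost increases by at most $\ve$. This contradicts the optimality of $x^*$.
\end{proof}

\begin{lemma}\label{lem:xostarget}
For XOS $v$ and an integer $m\ge1$, there is a budget-feasible-in-expectation mechanism $\mathcal M_y$ with expected value at least $\bigl(1-(1+1/m)^{-m}-1/m\bigr)y$ whenever $L_m\ge y$.
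\end{lemma}

\begin{proof}
We use $m$ slots, now with weights $s_j=1-(1+1/m)^{-j}$. These satisfy $s_j-s_{j-1}=(1-s_j)/m$. A plan consists of slots $x_1,\dots,x_m$ and \emph{credits} $a_{ij}\ge0$ such that
\[
\sum_{i\in I}a_{ij}\le\E_{S\sim x_j}\,v(S\cap G_I)\quad\text{for all }I,j,\qquad\quad
Q_i:=\frac1m\sum_js_ja_{ij}\le\frac ym\quad\text{for all }i .
\]
The plan $x_{-i}$ deletes $G_i$ and sets $i$'s credits to zero. Let $Q=\sum_iQ_i$ and $V=\frac1m\sum_{i,j}a_{ij}$. Then $Q\le V$, and $V$ is at most the expected value of the plan.

Use the VCG menus for $\Phi=\ln(Q+y/m)$, and evaluate all quantities at $x^*$. If $Q=0$, all prices are zero. Otherwise, by~\eqref{eq:marg}, player $i$'s price is at most $Q_i/(Q-Q_i+y/m)\le Q_i/Q$. So the budget is respected.

Suppose that $L_m\ge y$. We may assume $V<y$. Then the set $I$ of players with $Q_i=y/m$ has fewer than $m$ members. Choose $O\subseteq U-G_I$ with $c(O)\le1$ and $v(O)\ge y$, and let $w$ support $O$. Introduce a slot $m+1$ that buys $O$ and has credits $a_{i,m+1}=w(O\cap G_i)$.

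Simultaneously for all $j\le m$, replace slot $j$ and its credits by $1-\ve$ times those of slot $j$, plus $\ve$ times those of slot $j+1$. This changes $Q_i$ by
\[
\frac\ve m\Bigl(s_ma_{i,m+1}-\sum_{j=1}^m(s_j-s_{j-1})a_{ij}\Bigr).
\]
This quantity is nonpositive for $i\in I$, so for small $\ve>0$ the result is a plan. Summing over $i$, we see that $Q$ changes by $\frac\ve m(s_mv(O)-V+Q)$. The cost increases by at most $\ve/m$. Optimality of $x^*$ now gives $s_my-V+Q\le Q+y/m$, that is, $V\ge(s_m-1/m)y$.
\end{proof}

\subsection{Choosing the target: proof of Theorem~\ref{thm:limit}}

We may assume that $\ell$ is large. Let $m=\lfloor(\ell-1)/2\rfloor$ and $\ve=\sqrt{\ln\ell/\ell}$. The numbers $L_j^{-i}=\min_{|I|\le j}\OPT_{-(I\cup\{i\})}$ depend only on $c_{-i}$, and satisfy
\begin{equation}\label{eq:sandwich}
L_{j+1}\le L_j^{-i}\le L_j\le L_{j-1}^{-i}\le L_{j-1}.
\end{equation}

\begin{mechanism}
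With probability $\ve$, run Mechanism~\ref{mech:exp}. Otherwise, do the following.
\begin{enumerate}
\item Choose $j\in\{m+1,\dots,2m\}$ and $\xi\in[0,1)$ uniformly and independently. Let $\langle z\rangle$ be the largest point of $\{e^{\ve(n+\xi)}:n\in\mathbb Z\}$ that is at most $z$, with $\langle0\rangle=0$.
\item Call player $i$ \emph{active} if $\langle L_j^{-i}\rangle=\langle L_{j-1}^{-i}\rangle>0$, and let $y$ be this common value.
\item Give each active player her share and price in $\mathcal M_y$, run on all $k$ reports. Inactive players supply nothing.
\end{enumerate}
\end{mechanism}

Each player's menu depends only on the other reports, so the mechanism is truthful and IR. By~\eqref{eq:sandwich}, every active player has the same target $y=\langle L_j\rangle$. The total price is therefore at most that of a single mechanism $\mathcal M_y$, and the budget is respected.

Assume $L_\ell>0$. If $L_1\ge4L_\ell/\ve$, the first branch alone contributes at least $\frac27\ve L_1\ge L_\ell$. So suppose that $L_1<4L_\ell/\ve$. By~\eqref{eq:sandwich}, all players are active unless $\langle L_{j+1}\rangle\ne\langle L_{j-1}\rangle$. This event has probability at most
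\[
\frac1m\sum_{j=m+1}^{2m}\frac{\ln(L_{j-1}/L_{j+1})}\ve\le\frac{2\ln(L_1/L_\ell)}{m\ve}\le\frac{2\ln(4/\ve)}{m\ve}=O(\ve).
\]
When all players are active, we run $\mathcal M_y$ with $e^{-\ve}L_\ell\le y\le L_m\le\OPT$. Lemmas~\ref{lem:subtarget} and~\ref{lem:xostarget} then give expected value at least $(\alpha-O(1/m))y$. The theorem follows.\qed

\section{Universally budget-feasible and deterministic mechanisms}

Both mechanisms in this section use the following deterministic menus, with parameters $Z>1$ and $0<\kappa<\gamma\le1$. Call a set $S$ \emph{admissible} if $c_j(S\cap G_j)\le\gamma$ for all $j$. Let $R$ be the maximum of $F(S)Z^{-c(S)}$ over admissible sets, attained at $S^*$. Let $R_{-i}$ be the same maximum over admissible subsets of $U-G_i$.

Let $\hat R_i\ge R_{-i}$ be a \emph{reserve} that depends only on $c_{-i}$. Player $i$'s \emph{regular menu} contains the null entry. If $\hat R_i>0$, it also offers, for each $S$ such that $S_{-i}$ is admissible and $F(S)>0$, the bundle $S\cap G_i$ at price
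\[
\min\{\kappa,\tilde p_i(S)\},\qquad\text{where}\quad\tilde p_i(S)=\log_Z\bigl(F(S)/\hat R_i\bigr)-c(S_{-i}).
\]
An inadmissible $S$ gives negative utility, because $\kappa<\gamma$. An admissible $S$ gives utility at most $\log_Z(R/\hat R_i)$. This yields two facts.
\begin{enumerate}
\item[(R1)] If $R\le\hat R_i$, no regular entry gives $i$ positive utility.
\item[(R2)] If $R\ge\hat R_i>0$ and $\tilde p_i(S^*)\le\kappa$, then $S^*$ is a best regular entry for $i$.
\end{enumerate}
When $R>0$, let $z_i=1-F(S^*_{-i})/F(S^*)$. Lemma~\ref{lem:proxy} and $\hat R_i\ge F(S^*_{-i})Z^{-c(S^*_{-i})}$ give, for every $i$ with $\hat R_i>0$,
\begin{equation}\label{eq:shares}
\tilde p_i(S^*)\le-\log_Z(1-z_i),\qquad\text{and}\qquad\sum_jz_j\le1 .
\end{equation}
To break ties between players, we compare pairs (value, index) lexicographically.

\subsection{A universally budget-feasible mechanism}

Take $Z=9/2$, $\kappa=\log_Z3$, $\gamma=1$ and $\hat R_i=R_{-i}$. Let $\rho=\mu(1+\theta(Z-1))$. This is $9/2$ for XOS valuations and $29/4$ for subadditive ones.

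\begin{mechanism}\label{mech:univ}
Run (A) with probability $2\rho/(3\rho+2)$, and (B) otherwise.
\begin{enumerate}
\item[(A)] Give each player a best regular entry. Choose $S^*$ for her whenever (R2) applies.
\item[(B)] Besides the null entry, offer player $i$ price $1$ for any nonempty $T\subseteq G_i$ such that $v(T)\ge2\OPT_{-i}/(\rho+2)$ and $(v(T),i)>(\opt_j,j)$ for all $j\ne i$. Break ties in favor of selling.
\end{enumerate}
\end{mechanism}

\begin{theorem}\label{thm:univ}
Mechanism~\ref{mech:univ} is universally budget-feasible, and has expected value at least $L_1/(3\rho/2+1)$. Its ratio is thus at most $7.75$ for XOS valuations and $11.875$ for subadditive ones.
\end{theorem}

\begin{proof}
Both branches are given by menus. In (B), only the player with the largest pair $(\opt_i,i)$ can sell. In (A), nothing is bought if $R=0$. Otherwise, \eqref{eq:shares} shows that player $i$ is paid at most $\min\{\kappa,-\log_Z(1-z_i)\}$. Lemma~\ref{lem:cap} applies with $\beta=1/\ln Z$, because $Z^{-\kappa}+Z^{\kappa-1}=\frac13+\frac23$. So both branches respect the budget.

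Assume $L_1>0$, and let $O$ attain $\OPT_{-i}$. Since $Z^t\le1+(Z-1)t$ on $[0,1]$, Lemma~\ref{lem:proxy}(b) gives
\[
\OPT_{-i}\le\mu\,\E F(O[\theta])\le\mu R_{-i}\,\E Z^{c(O[\theta])}\le\rho R_{-i}.
\]
If $\tilde p_i(S^*)\le\kappa$ for all $i$, then (A) buys $S^*$, whose value is at least $R\ge L_1/\rho$.

Otherwise, $F(S^*)Z^{-c(S^*_{-i})}>3R_{-i}$ for some $i$, whereas $F(S^*_{-i})Z^{-c(S^*_{-i})}\le R_{-i}$. Hence
\[
\opt_i\ge v(S^*\cap G_i)>2R_{-i}\ge2\OPT_{-i}/\rho .
\]
As $\OPT\le\OPT_{-i}+\opt_i$, we obtain $\max_j\opt_j\ge2\OPT/(\rho+2)$. So the player with the largest pair sells in (B), and her bundle has value at least $2L_1/(\rho+2)$.

In either case, the expected value is at least $2L_1/(3\rho+2)$.
\end{proof}

\subsection{A deterministic mechanism}

Take $Z=2^{12}$, $\kappa=1/12$ and $\gamma=1/3$. Let $a_j$ and $A_j$ be the largest values of a bundle in $G_j$ of cost at most $1/3$ and at most $5/12$, respectively. Let $t(i)$ be the player $j\ne i$ with the largest pair $(a_j,j)$. Let $i_1$ be the player with the largest such pair overall, and let $i_2=t(i_1)$. Note that $t(i)=i_1$ for all $i\ne i_1$.

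\begin{mechanism}\label{mech:det}
Offer player $i$ the regular menu with reserve $\hat R_i=\max\{R_{-i},2a_{t(i)}\}$. Also offer her a \emph{bonus} price of $5/12$ for any nonempty $T\subseteq G_i$ such that
\[
v(T)\ge R_{-i}/2,\qquad(v(T),i)>(a_{t(i)},t(i)),\qquad(v(T),i)>(A_j,j)\ \ \text{for all }j\notin\{i,t(i)\}.
\]
Give her a best entry, choosing a bonus entry if possible. Among best regular entries, prefer $S^*$ if $R>2a_{i_1}$, and prefer the null entry otherwise.
\end{mechanism}

\begin{theorem}\label{thm:det}
Mechanism~\ref{mech:det} is budget-feasible, and obtains value at least $\Bench(3)/149$ for every subadditive valuation.
\end{theorem}

\begin{proof}
Each menu depends only on the other reports, so the mechanism is truthful and IR. By Lemma~\ref{lem:proxy}, $R\le R_{-i}+a_i$ for all $i$.

\emph{Budget.} If $i\ne i_1$ takes a bonus for $T$, then $v(T)\le A_i$. So $i$ has the largest pair $(A_j,j)$ among the players other than $i_1$. Thus at most one player besides $i_1$ takes a bonus.

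If $R\le2a_{i_1}$, then (R1) applies to every $i\ne i_1$. So at most two players are paid, and each receives at most $5/12$.

If $R>2a_{i_1}$, then $0<\hat R_i\le R$ and $z_i\le a_i/F(S^*)<1/2$ for all $i$. By~\eqref{eq:shares} and convexity,
\[
\tilde p_i(S^*)\le-\kappa\log_2(1-z_i)\le2\kappa z_i\le\kappa .
\]
By (R2), every player who takes no bonus supplies her part of $S^*$. The total payment is at most $2\cdot\frac5{12}+2\kappa=1$.

\emph{Value.} Let $O$ attain $\Bench(3)$. Delete from $O$ the part of $i_1$ and the two most expensive other parts. The remaining set $O'$ is admissible, and $v(O')\ge\Bench(3)$. If $a_{i_1}=0$, then $v(O')=0$ and we are done. So assume $a_{i_1}>0$. We claim that the value $Y$ obtained satisfies
\begin{equation}\label{eq:detvalue}
Y\ge\max\{R_{-i_1}/3,\ a_{i_2}\}.
\end{equation}
This is immediate if $i_1$ takes a bonus. If another player $i$ takes one, then $Y\ge a_{i_1}$ and $R\le R_{-i}+a_i\le3Y$. If nobody takes one and $R>2a_{i_1}$, then we buy $S^*$, and $Y\ge R$.

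It remains to show that somebody takes a bonus when $R\le2a_{i_1}$. Let $q$ have the largest pair $(A_j,j)$ among the players other than $i_1$.
\begin{itemize}
\item If $(A_q,q)>(a_{i_1},i_1)$, then $A_q\ge R/2$, and a bundle attaining $A_q$ qualifies for the bonus. It gives $q$ nonnegative utility, so she takes a bonus by (R1).
\item Otherwise, a bundle attaining $a_{i_1}$ qualifies for the bonus. It gives $i_1$ utility at least $\frac5{12}-\frac13=\kappa$, which no regular entry exceeds.
\end{itemize}
This proves~\eqref{eq:detvalue}.

Finally, scan the parts of $O'$, closing a group as soon as its cost exceeds $1/6$. At most five groups are closed. Setting aside the last part of each closed group splits $O'$ into at most five single parts and at most six groups of cost at most $1/6$. Each single part has value at most $a_{i_2}\le Y$. Each group $S$ has
\[
v(S)\le2F(S)\le2Z^{1/6}R_{-i_1}=8R_{-i_1}\le24Y.
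\]
By subadditivity, $v(O')\le5Y+6\cdot24Y=149Y$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABL} I.~Anagnostides, K.~Bhawalkar, C.~Liaw, A.~Mehta, G.~Velegkas, and W.~Zheng. From compensation design to budget-feasible mechanisms: a constant approximation for subadditive valuations. arXiv:2608.04337, 2026.
\bibitem{AGN} N.~Anari, G.~Goel, and A.~Nikzad. Mechanism design for crowdsourcing: an optimal $1-1/e$ competitive budget-feasible mechanism for large markets. In \emph{FOCS}, 2014.
\bibitem{BCGL} X.~Bei, N.~Chen, N.~Gravin, and P.~Lu. Budget feasible mechanism design: from prior-free to Bayesian. In \emph{STOC}, 2012.
\bibitem{CC} H.~Chan and J.~Chen. Truthful multi-unit procurements with budgets. In \emph{WINE}, 2014.
\bibitem{DD} S.~Dobzinski and S.~Dughmi. On the power of randomization in algorithmic mechanism design. \emph{SIAM J. Comput.}, 42(6), 2013.
\bibitem{GH} A.~Goldberg and J.~Hartline. Competitiveness via consensus. In \emph{SODA}, 2003.
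\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{HH} B.~Ha and J.~Hartline. Mechanism design via consensus estimates, cross checking, and profit extraction. In \emph{SODA}, 2012.
\bibitem{LS} R.~Lavi and C.~Swamy. Truthful and near-optimal mechanism design via linear programming. \emph{J. ACM}, 58(6), 2011.
\bibitem{NPS} R.~Neogi, K.~Pashkovich, and C.~Swamy. Multidimensional budget-feasible mechanism design. arXiv:2508.09367, 2025.
\bibitem{Singer} Y.~Singer. Budget feasible mechanisms. In \emph{FOCS}, 2010.
\end{thebibliography}

\end{document}
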